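\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{algo}{Algorithm}

\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\row}{\operatorname{row}}
\newcommand{\col}{\operatorname{col}}

\title[The $k$ Smallest Bases in Constant Time per Base]{Computing the $k$ Smallest Bases of Matroids and Graphs in Constant Time per Base}
\author{Claude}
\date{Autonomous unpublished manuscript}

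\begin{document}

\begin{abstract}
Finding the $k$ lightest bases of a weighted matroid is a classical problem of combinatorial optimization.
For general matroids, the standard algorithms solve a new optimization problem for every base they output.
For spanning trees of a graph with $n$ vertices and $m$ edges, the best published bound dates from the 1990s and is $O(\min(n,k)^{1/2})$ time per tree.
We show that constant expected time per base suffices, in every matroid.
The $k$ smallest bases of a matroid of rank $r$ on $m$ elements can be found with $O(rm+k)$ operations and independence queries, and the $k$ smallest spanning trees can be found in optimal $O(m+k)$ time.
We also list all bases below a given weight in constant amortized time each.
The algorithms use collapses, deletions, and minimal witnesses resembling those that Luo, Morozov, and Scoccola used to compute Betti tables of filtered graphs.
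\end{abstract}

\maketitle

\section{Introduction}

\paragraph{The $k$ best solutions}
A $k$-best problem asks for $k$ solutions of an optimization problem that are no worse than any of the others.
Such lists are used when the final choice depends on criteria that the objective function does not capture; see the survey \cite{survey}.
One cannot hope to do better than the cost of one optimization plus constant time per solution, with each solution described by its difference from an earlier one.
Eppstein \cite{paths} attained this bound for shortest paths.

\paragraph{Spanning trees and matroid bases}
Gabow \cite{gabow} studied the corresponding problem for spanning trees in 1977, and his algorithm was improved in \cite{kim,fre85,epp92,fre97,egin}.
To our knowledge, the best published bound is still that of Eppstein, Galil, Italiano, and Nissenzweig \cite{egin}: one minimum spanning tree computation plus $O(k\min(n,k)^{1/2})$ time.
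For general matroids, the binary partition method \cite{gabow,hq} computes a second-best base of a minor for every base it outputs, and each such computation may test every single-element exchange.

\paragraph{Minimal filtered graphs}
Luo, Morozov, and Scoccola \cite{lms} compute the Betti tables of zero-dimensional persistent homology in two steps.
First, they collapse and delete the edges that do not affect the invariant.
In the resulting \emph{minimal} graph, everything that is left contributes to the output.
Second, they obtain the next layer of the output, the second Betti table, from the \emph{minimal witnesses} of the edges that close cycles.
The grade of such a witness is determined by the time at which the two ends of the edge merge in a dendrogram.

Our algorithms have two analogous steps for a different invariant, the set of bases whose weight lies below a threshold.
Minimality lets us charge the size of each subproblem to the bases it produces.
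Minimal witnesses then generate the next layer, which here consists of the bases two exchanges away from the optimum.

\paragraph{Contributions}
We ask whether the $k$ smallest bases of a matroid can be found in constant time each, and we show that they can.
All our algorithms are Las Vegas: the answer is always correct, and the time bounds hold in expectation.

\begin{theoremx}\label{thm:matroid}
Let $M$ be a weighted matroid of rank $r\geq1$ on $m$ elements, given by an independence oracle.
Its $k$ smallest bases can be computed in $O(rm+k)$ time, counting each oracle call as one step.
If $M$ is given by an $r\times m$ matrix over any field, then $O(r^2m+k)$ operations suffice, with no oracle.
\end{theoremx}

The term $k$ is also a lower bound on the number of oracle calls (Proposition~\ref{prop:lower}).
For graphs we make the preprocessing linear as well, so that the running time matches the size of the input plus that of the output.

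\begin{theoremx}\label{thm:graph}
The $k$ smallest spanning trees of a connected graph with $m$ edges and real weights can be computed in $O(m+k)$ time.
\end{theoremx}

Both results rest on the following one, in which a weight is given in place of $k$.

\begin{theoremx}\label{thm:list}
Given $h\in\mathbb R$, the $N$ bases of weight at most $h$ can be listed within the bounds of Theorems~\ref{thm:matroid} and~\ref{thm:graph}, with $N$ in place of $k$.
\end{theoremx}

\paragraph{Structure of the paper and summary of the approach}
Section~\ref{sec:background} fixes notation and states the results we quote.
Section~\ref{sec:theory} proves two structural theorems, and Section~\ref{sec:algorithms} turns them into algorithms.
Section~\ref{sec:oracle} removes the oracle for linear matroids and proves the lower bound.
Two elementary selection lemmas are in Appendix~\ref{sec:technical}.

We arrange all bases in a search tree whose nodes are minors, each stored in minimal form.
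Theorem~\ref{thm:two} describes how to obtain the minimal forms of all children of a node from its minimal witnesses, and this yields Theorem~\ref{thm:list}.
It remains to find the $k$th smallest weight.
Theorem~\ref{thm:spread} shows that, if the search tree is built from a random order on the elements, two random bases below any fixed threshold are usually separated after a constant number of generations.
A sample of the subtrees at that depth therefore predicts the $k$th smallest weight, and the cost of recursing on the sample decreases geometrically.

\paragraph{Remark about the model}
We use a random access machine with random bits, in which weights are only added, subtracted, and compared.
The first base is output explicitly.
Every other base is output as a \emph{record} holding its weight, a pointer to an earlier record, and one exchange.
After preprocessing, each oracle query is a recorded base with at most four elements changed.
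The output is not sorted; already for a cycle, sorting it would sort the edge weights.
We do not optimize constants, and we do not know whether randomization can be avoided.

\paragraph{Related work}
The closest earlier results are \cite{fre97,egin} for graphs and \cite{hq} for matroids.
From \cite{lms} we take some terminology, and none of its theorems are needed.
Contraction and deletion were used for spanning trees by Eppstein \cite{epp92}, who reduces the input to $O(k)$ edges; the first step in our proof of Theorem~\ref{thm:graph} is his reduction.
Our search tree is a partition of the solution space in the manner of Murty \cite{murty} and Lawler \cite{lawler}.
Listing \emph{all} spanning trees in constant amortized time is classical \cite{kr,stu}.
Selection by sampling goes back to Floyd and Rivest \cite{fr}, and comparing sets by their first elements in a random order is the idea behind Broder's min-wise hashing \cite{broder}.

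\section{Background}\label{sec:background}

Throughout, $M$ is a matroid on a set $E$ with weights $w:E\to\mathbb R$.
We fix a total order $\prec$ on $E$ by comparing weights and breaking ties by index.
We write $B-Y+X$ for $(B\setminus Y)\cup X$.

\paragraph{Exchanges}
A \emph{swap} of a base $B$ is a pair $(e,f)$ with $e\in B$ and $f\notin B$ such that $B-e+f$ is a base.
Its \emph{gain} is $w(f)-w(e)$.
We often identify a swap with the base it produces.

\begin{theorem}\label{thm:exchange}
Let $B$ and $T$ be bases.
\begin{enumerate}
\item \textup{(Brualdi \cite{brualdi}.)} Some perfect matching between $B\setminus T$ and $T\setminus B$ consists of swaps of $B$.
\item \textup{(\cite[Theorem~39.13]{schrijver}.)} If exactly one perfect matching between $Y\subseteq B$ and $X\subseteq E\setminus B$ consists of swaps of $B$, then $B-Y+X$ is a base.
\item \textup{(Greene \cite{greene}.)} For each $X\subseteq T\setminus B$ there is $Y\subseteq B\setminus T$ such that $B-Y+X$ and $T-X+Y$ are both bases.
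\end{enumerate}
\end{theorem}

Let $Y\subseteq B$ have two elements, and consider the elements $x\notin B$ for which $B-Y+x$ is independent.
Two of them, $x$ and $z$, are \emph{parallel over $Y$} if $x=z$ or $B-Y+x+z$ is not a base.
This is parallelism in the contraction $M/(B\setminus Y)$, so it is an equivalence relation.

Passing to the dual matroid, complementing bases, negating $w$, and reversing $\prec$ exchanges the two entries of every swap, and shifts the weights of all bases by the same constant.
We refer to this as \emph{duality}.

\paragraph{Instances and windows}
For a base $B$ and a set $U\subseteq E$, let $\B(B,U)$ be the set of bases $T$ with $T\sd B\subseteq U$.
These correspond to the bases of the minor in which $B\setminus U$ is contracted and the other elements outside $U$ are deleted.
The pair $I=(B,U)$ is an \emph{instance} if its \emph{root} $B$ has minimum weight in $\B(I)$.
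The \emph{swaps of $I$} are the swaps of $B$ with both entries in $U$.
By Theorem~\ref{thm:exchange}(1), $(B,U)$ is an instance if and only if all these swaps have non-negative gain.
The \emph{distance} of $T\in\B(I)$ is $|T\setminus B|$.

A \emph{window} $\Lambda$ is an interval $(-\infty,h)$ with $h\leq\infty$, or $(-\infty,h]$ with $h<\infty$.
Given a window, a base or swap is \emph{light} if the weight of the base lies in it.
For a set $Z$ of bases, let $\tau_k(Z,h)$ be the minimum of $h$ and the $k$th smallest weight in $Z$, counted with multiplicity.
If $|Z|<k$, we set $\tau_k(Z,h)=h$.

\paragraph{Spanning trees}
In a graph, $(e,f)$ is a swap of a spanning tree exactly when $e$ lies on the tree path joining the ends of $f$.

\begin{theorem}[Karger--Klein--Tarjan \cite{kkt}; Dixon--Rauch--Tarjan \cite{drt}]\label{thm:sensitivity}
A minimum spanning tree of a connected multigraph can be found in expected linear time.
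Given such a tree, one can find in expected linear time a heaviest edge on the tree path of each non-tree edge, and, for each tree edge, a lightest non-tree edge whose path contains it, if there is one.
\end{theorem}

\section{Theory}\label{sec:theory}

Fix an instance $I=(B,U)$ and a window $\Lambda$ containing $w(B)$.
The following terms are modeled on those of \cite{lms}.

\begin{definition}
The \emph{table} of $I$ is its set of light swaps.
An element of $U$ that occurs in no light swap is \emph{collapsible} if it lies in $B$, and \emph{deletable} otherwise.
The instance is \emph{minimal} if it has no such elements.

For $e\in B\cap U$ occurring in a swap of $I$, the \emph{minimal witness} $\mu(e)$ is the $\prec$-least $f$ such that $(e,f)$ is a swap of $I$.
Dually, for $f\in U\setminus B$, the minimal witness $\mu(f)$ is the $\prec$-greatest $e$ such that $(e,f)$ is a swap of $I$.
\end{definition}

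An element occurs in the table if and only if its swap with its minimal witness is light.
For a graph and $U=E$, the number $w(\mu(f))$ is the time at which the ends of $f$ merge in the dendrogram of $B$, as in \cite{lms}.

\begin{lemma}\label{lem:minimal}
Let $Y\subseteq B\cap U$ and $X\subseteq U\setminus B$ satisfy $w(B-Y+X)\in\Lambda$.
Every perfect matching between $Y$ and $X$ that consists of swaps is contained in the table.
Consequently, removing all collapsible and deletable elements from $U$ gives a minimal instance with the same light bases.
\end{lemma}
\begin{proof}
The gains in the matching are non-negative and add up to $w(X)-w(Y)$, so none exceeds this number.
For the second claim, Theorem~\ref{thm:exchange}(1) now shows that, if $T\in\B(I)$ is light, every element of $T\sd B$ occurs in the table.
\end{proof}

The table consists of the light bases at distance one.
We cannot afford to find those at distance two by trying pairs of swaps.

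\begin{example}
Let $B$ be a path with $a$ edges, and add $b$ parallel edges joining its ends, with all weights equal.
There are $ab$ swaps, and no spanning tree at distance two.
\end{example}

For two-element sets $Y\subseteq B$ and $X\subseteq E\setminus B$, write $[Y,X]=B-Y+X$.
Call $[Y,X]$ \emph{full} if all four pairs in $Y\times X$ are in the table.
Let $\mu(Y)$ be the $\prec$-least of the $\mu(e)$ with $e\in Y$, and let $\mu(X)$ be the $\prec$-greatest of the $\mu(f)$ with $f\in X$.

\begin{theorem}\label{thm:two}
Let $I$ be minimal, and let $L$ be its set of light bases at distance two.
\begin{enumerate}
\item Suppose that $(e,f)$ and $(e',f')$ are in the table, that $(e,f')$ is not, and that $w(B)$ plus the two gains lies in $\Lambda$.
Then $[\{e,e'\},\{f,f'\}]\in L$.
Every member of $L$ that is not full arises in this way.
\item Let $L'\subseteq L$ contain every member of $L$ that is not full, and every member of the form $[\{e,\mu(f)\},\{f,\mu(e)\}]$ with $(e,f)$ in the table.
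Suppose that $L'$ satisfies the two rules
\begin{itemize}
\item[(R)] if $[Y,\{\mu(Y),f\}]\in L'$, then every full $[Y,\{f,x\}]\in L$ is in $L'$;
\item[(R$^*$)] if $[\{\mu(X),e\},X]\in L'$, then every full $[\{e,y\},X]\in L$ is in $L'$.
\end{itemize}
Then $L'=L$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first prove (1).
Since $(e,f')$ is not in the table, $e\neq e'$ and $f\neq f'$.
By Lemma~\ref{lem:minimal}, the other matching $\{(e,f'),(e',f)\}$ cannot consist of swaps, so Theorem~\ref{thm:exchange}(2) gives a base.
Conversely, each member of $L$ has a matching contained in the table, by Theorem~\ref{thm:exchange}(1) and Lemma~\ref{lem:minimal}.
If the member is not full, a pair of the other matching is missing from the table, and we name this pair $(e,f')$.

We now prove (2).
Number the elements of $E$ in the order $\prec$, and let $\Phi[Y,X]$ be the sum of the numbers of $X$ minus the sum of the numbers of $Y$.
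Suppose that $[Y,X]\in L\setminus L'$ minimizes $\Phi$.
It is full.

Assume that $\mu(Y)\notin X$.
The set $B-Y+\mu(Y)$ is independent, and the two elements of $X$ are not parallel over $Y$.
So we can write $X=\{f,x\}$ with $f$ not parallel to $\mu(Y)$.
Fullness gives $\mu(Y)\prec x$.
Hence $[Y,\{\mu(Y),f\}]$ is a light base with smaller $\Phi$, and it lies in $L'$.
Rule (R) puts $[Y,X]$ in $L'$, a contradiction.

Thus $\mu(Y)\in X$ and, by duality, $\mu(X)\in Y$.
Write $Y=\{e,\mu(X)\}$ and $X=\{f,\mu(Y)\}$.
Since $(e,\mu(Y))$ is a swap, we have $\mu(e)\preceq\mu(Y)\preceq\mu(e)$, so $\mu(Y)=\mu(e)$.
Dually, $\mu(X)=\mu(f)$.
As $(e,f)$ is in the table, $[Y,X]\in L'$ by hypothesis, which is again a contradiction.
\end{proof}

We next organize the bases at all distances into a tree.

\begin{construction}\label{con:children}
Let $\pi$ be any total order on $E$.
The \emph{leader} of a swap $\sigma=(e,f)$ of $I$ is whichever of $e$ and $f$ comes first in $\pi$.
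If the leader is $f$, call $x$ \emph{blocked} when $(x,f)$ is a swap and $x\succ e$.
If the leader is $e$, call $x$ blocked when $(e,x)$ is a swap and $x\prec f$.
Let $U_\sigma$ consist of the unblocked elements of $U\setminus\{e,f\}$ that come after the leader in $\pi$.
The \emph{child} of $I$ at $\sigma$ is $I_\sigma=(B-e+f,\,U_\sigma)$.
\end{construction}

\begin{lemma}\label{lem:partition}
Each $I_\sigma$ is an instance, and the sets $\B(I_\sigma)$ partition $\B(I)\setminus\{B\}$.
The child containing a given light base at distance two is determined by $O(1)$ comparisons and lookups in the table of $I$.
\end{lemma}
\begin{proof}
Let $(e',f')$ be a swap of $I_\sigma$, where $\sigma=(e,f)$.
By Theorem~\ref{thm:exchange}(1), either $(e',f')$ is a swap of $I$, and so has non-negative gain, or both $(e,f')$ and $(e',f)$ are.
In the latter case we use that $e'$ and $f'$ are not blocked.
If the leader is $f$, then $w(e')\leq w(e)\leq w(f')$.
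If it is $e$, then $w(e')\leq w(f)\leq w(f')$.
So $I_\sigma$ is an instance.

Let $T\in\B(I)\setminus\{B\}$, and let $a$ be the first element of $S=T\sd B$ in $\pi$.
By Theorem~\ref{thm:exchange}(1), some element of $S$ forms a swap with $a$.
Let $b$ be the $\prec$-least such element if $a\in B$, and the $\prec$-greatest otherwise.
We have $T\in\B(I_\sigma)$ exactly when $\{e,f\}\subseteq S\subseteq\{e,f\}\cup U_\sigma$.
This holds exactly when $\sigma$ has leader $a$ and other entry $b$, which proves the partition.
If $T$ is light, then so is the root of this child.
Hence $b$ can be found by considering only swaps in the table.
\end{proof}

Iterating the construction with the same order gives the \emph{search tree} of $I$ and $\pi$.
Every base in $\B(I)$ is the root of exactly one of its nodes, and weights do not decrease from a node to its children.
The depth of this node is the distance of the base, because the entries of a swap are never changed again.
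In particular, the depth does not depend on $\pi$.

\begin{lemma}\label{lem:many}
Let $T\in\B(I)$ have distance $\ell$, and let $J\subseteq T\sd B$.
At least $2^{\ell-|J|}$ bases $T'$ satisfy $w(T')\leq w(T)$ and $J\subseteq T'\sd B\subseteq T\sd B$.
\end{lemma}
\begin{proof}
Choose an order $\pi$ that begins with $J$, and follow $T$ down the search tree.
As long as the difference between $T$ and the current root meets $J$, the next leader lies in $J$.
After $j\leq|J|$ steps we therefore reach an instance $I'=(B',U')$ with $J\subseteq B'\sd B$, in which $T$ has distance $\ell-j$.

For each $X\subseteq T\setminus B'$, Theorem~\ref{thm:exchange}(3) gives $Y\subseteq B'\setminus T$ such that $T_X=B'-Y+X$ and $T-X+Y$ are bases.
Both lie in $\B(I')$, and their weights add up to $w(B')+w(T)$.
The second has weight at least $w(B')$, so $w(T_X)\leq w(T)$.
The $2^{\ell-j}$ bases $T_X$ are distinct, and $T_X\sd B=(B'\sd B)\cup X\cup Y$ lies between $J$ and $T\sd B$.
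\end{proof}

To sample subtrees, we need the light bases to be spread over many of them.
This can fail for a fixed order.

\begin{example}
Join two vertices by a tree edge $e$, by $b$ further parallel edges, and by a path made of $a$ tree edges and one non-tree edge $f$.
Let all weights be equal, let $e$ be the $\prec$-greatest tree edge, and let $f$ come first in $\pi$.
The child at $(e,f)$ contains $ab+1$ of the $(a+1)(b+1)+1$ spanning trees.
If many copies are glued at a vertex, a single node can keep almost all trees for any prescribed number of generations.
\end{example}

\begin{theorem}\label{thm:spread}
Let $I$ have $N$ light bases, and let $\pi$ be a random order whose restriction to the elements occurring in the table is uniform.
For a node $D$ of the search tree, let $N_D$ be the number of light bases in $\B(D)$.
For every $c\geq1$,
\[
\mathbb E\sum_{D\text{ of depth }c}N_D^2\;\leq\;\varepsilon_c\,N^2,
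\qquad\text{where}\quad \varepsilon_c=2^{-c/4}+(20/21)^c .
\]
\end{theorem}
\begin{proof}
Fix a light base $T$ of distance $\ell\geq c$, and let $S=T\sd B$, so that $|S|=2\ell$.
It suffices to show that, in expectation, at most $\varepsilon_cN$ light bases $T'$ lie in the same node of depth $c$ as $T$.
Write $S'=T'\sd B$.
Call a light base $T'$ \emph{near} if $|S\sd S'|\leq\ell/10$, and \emph{far} otherwise.

Group all light bases $T'$ by the set $J=S'\setminus S$.
Within a group, $T'$ is determined by $S\setminus S'$.
So the number of near bases in a group is at most
\[
\sum_{i\leq\ell/10}\binom{2\ell}{i}\leq(20\,\mathrm e)^{\ell/10}\leq2^{0.6\ell}.
\]
Suppose that a group contains a near base $T'$.
Then $|J|\leq\ell/10$, and $T'$ has distance at least $\ell-\ell/20$.
Lemma~\ref{lem:many} gives at least $2^{0.85\ell}$ light bases whose difference from $B$ lies between $J$ and $S'$, and they all belong to this group.
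Thus near bases make up at most a fraction $2^{-\ell/4}$ of each group, and there are at most $2^{-c/4}N$ of them.

If $T'$ is far, then $|S\cap S'|\leq2\ell$ gives $|S\cap S'|/|S\cup S'|\leq20/21$.
Suppose that $T$ and $T'$ lie in the same node $(B',U')$ of depth $c$.
The $c$ leaders on the way to this node belong to $S\cap S'$.
They precede all elements of $U'$, and $S\sd S'=T\sd T'\subseteq U'$.
Hence the first $c$ elements of $S\cup S'$ in $\pi$ lie in $S\cap S'$.
By Lemma~\ref{lem:minimal}, $\pi$ is uniform on $S\cup S'$, so this has probability at most $(20/21)^c$.
\end{proof}

\section{Algorithms}\label{sec:algorithms}

\subsection{Outline and background}

Algorithm~\ref{alg:swaps} computes the table of a graph by repeatedly making the graph minimal.
Algorithm~\ref{alg:two} implements Theorem~\ref{thm:two}.
Algorithm~\ref{alg:list} uses it to traverse the search tree, and Algorithm~\ref{alg:select} finds the $k$th smallest weight.

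We say that an algorithm \emph{lists a set with overhead $a$} if it outputs each member once and, for every $t$, the expected time until it has output $t$ members or has stopped is $O(a+t)$.

\paragraph{Collections}
We store an instance in minimal form, as the record of its root together with its table.
The set $U$ is never stored.
A \emph{collection} $\C$ is a list of instances with light roots and pairwise disjoint sets of bases, whose union is denoted $\B(\C)$.
Its \emph{size} $|\C|$ is the number of roots plus the number of table entries.
To \emph{trim} $\C$ to a smaller window is to discard the instances and swaps that are no longer light, which takes $O(|\C|)$ time.

\paragraph{Heaps and dictionaries}
Dictionaries are hash tables, with constant expected time per operation.
A binary heap can be built in linear time.
Searching it from the top lists its keys in a given window with constant overhead.
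Given two heaps, the pairs of keys whose sum lies in a window can also be listed with constant overhead: list the keys of the first that fit with the minimum of the second, and search the second for each of them.

We keep $\row(e)=\{f:(e,f)\text{ is in the table}\}$ in a heap ordered by $\prec$, and $\col(f)=\{e:(e,f)\text{ is in the table}\}$ in a heap ordered by $\succ$.
Their top elements are the minimal witnesses.

\begin{algo}[Light swaps of a graph]\label{alg:swaps}
\emph{Input:} a graph, a minimum spanning tree $B$, and a window.
\begin{enumerate}
\item Root $B$. Split the tree path of each non-tree edge $f$ at its highest vertex into at most two non-empty vertical paths. Call these \emph{fragments}, with label $f$ and weight $w(f)$.
\item Regard each fragment as a non-tree edge joining its ends. By Theorem~\ref{thm:sensitivity}, find a swap of least gain for every tree edge and every fragment.
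\item Collapse the tree edges, and delete the fragments, for which this swap does not exist or is not light. Here swaps are always weighed as bases of the original graph. Stop if no fragment remains.
\item Output the distinct swaps found for the remaining tree edges and fragments, replacing fragments by their labels.
\item Remove from each fragment the tree edges just output with it. Replace it by the non-empty paths that remain, with the same label. Go to line 2.
\end{enumerate}
\end{algo}

In the next algorithm, to \emph{report} a base is to output it unless it has been output before.

\begin{algo}[Light bases at distance two]\label{alg:two}
\emph{Input:} an instance with its table.
\begin{enumerate}
\item Build the heaps $\row(e)$ and $\col(f)$. Let $g(x)$ be the gain of the swap formed by $x$ and $\mu(x)$.
\item List the pairs $(e,f')$ with $e\in B$, $f'\notin B$, and $w(B)+g(e)+g(f')\in\Lambda$. For each pair that is not in the table, report all $[\{e,e'\},\{f,f'\}]$ with $f\in\row(e)$, $e'\in\col(f')$, and weight in $\Lambda$.
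\item For each $(e,f)$ in the table, report $[\{e,\mu(f)\},\{f,\mu(e)\}]$ if it is a light base at distance two.
\item Process each base that has been output exactly once, including those output in this line. If it has the form $[Y,\{\mu(Y),f\}]$, call $\mathsf{extend}(Y,f)$. If it has the form $[\{\mu(X),e\},X]$, make the dual call.
\end{enumerate}

The call $\mathsf{extend}(Y,f)$ works as follows.
Let $e$ be the $\prec$-least element of $Y$.
Let $H_Y$ be the top part of the heap $\row(e)$ formed by the nodes $x$ with $w(B)-w(Y)+w(\mu(Y))+w(x)\in\Lambda$; it is not built explicitly.
A node $x$ is a \emph{candidate} if $w(B)-w(Y)+w(f)+w(x)\in\Lambda$.
A \emph{block} is a maximal connected set of nodes of $H_Y$ that are parallel over $Y$.
Its \emph{exits} are the nodes of $H_Y$ outside the block whose parents are in it.
The call visits the top of the heap, and a visit to $x$ does the following.
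\begin{itemize}
\item If $x$ is not a candidate, return.
\item If $x$ is not parallel to $f$, report $[Y,\{f,x\}]$ and visit the children of $x$.
\item Otherwise, look up under the key $(Y,x)$ a heap of the exits of the block of $x$. If there is none, traverse the block, report $[Y,\{\mu(Y),z\}]$ for each of its nodes $z$, and build and store this heap. Then visit the exits that are candidates.
\end{itemize}
\end{algo}

To \emph{expand} an instance, we run Algorithm~\ref{alg:two} and assign each base it outputs to the child containing it, using Lemma~\ref{lem:partition}.
The bases of $I$ at distance two are exactly the swaps of its children.
So this produces the tables of all children with light roots, and a record for each new base.

\begin{algo}[All light bases]\label{alg:list}
\emph{Input:} a collection $\C$.
\begin{enumerate}
\item Let $\pi$ be the index order. Output the roots and swaps of $\C$, and put its instances in a queue.
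\item While the queue is not empty, remove an instance and expand it, outputting the bases as they are found. Put its children with light roots in the queue.
\end{enumerate}
\end{algo}

In the last algorithm $c=200$, so that $\varepsilon_c<1/4000$.
The window is $(-\infty,h)$, and the current collection is trimmed whenever $h$ decreases.

\begin{algo}[The $k$th smallest weight]\label{alg:select}
\emph{Input:} a collection $\C$ for the window $(-\infty,h)$, and $k\geq1$.
\emph{Output:} $\tau_k(\B(\C),h)$.
\begin{enumerate}
\item Set $h\gets\tau_k(Z,h)$, where $Z$ is the set of roots and swaps of $\C$.
\item Draw a uniformly random order $\pi$ on the elements occurring in the tables of $\C$; all other elements come after them. Set $\D\gets\C$ and $P\gets\emptyset$.
\item Repeat $c$ times. Add the roots of $\D$ to $P$. Set $h\gets\tau_k(Z,h)$, where $Z$ is the set of light bases at distance two in the instances of $\D$. Expand all instances of $\D$, and replace them by their children with light roots.
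\item Set $h\gets\tau_k(P,h)$. If $\D$ is empty, return $h$.
\item Form $\D'$ by keeping each instance of $\D$ independently with probability $1/100$. Recursively compute $x=\tau_{\lceil k/10\rceil}(\B(\D'),h)$.
\item Apply Lemma~\ref{lem:test} to the light bases of $\D$ with guess $x$. On failure, restore the state after line 1 and go to line 2. On success, set $h\gets\tau_k(\B(\D),h)$.
\item List the light bases of $\D$, add them to $P$, and return $\tau_k(P,h)$.
\end{enumerate}
\end{algo}

\subsection{Complexity and correctness}

\begin{lemma}\label{lem:swaps}
Algorithm~\ref{alg:swaps} lists the light swaps with overhead $m$.
\end{lemma}
\begin{proof}
The algorithm maintains the following invariant.
The pairs formed by a fragment and a tree edge on it correspond to distinct swaps that have not been output, and these include all light swaps that have not been output.
Line 3 removes only pairs that are not light, and line 5 removes exactly the pairs just output.
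The invariant proves correctness.
It also shows that the current tree is a minimum spanning tree in line 2.

Line 1 takes linear time using nearest common ancestors \cite{ht}.
A round of lines 2--5 takes expected time linear in the number of tree edges and fragments.
In line 5, fragments remain vertical, so one bucket sort by depth orders the cuts along all of them.

Suppose that $s$ tree edges and fragments survive line 3.
The graph is now minimal, and every survivor belongs to one of the $u$ swaps output in line 4, so $s\leq2u$.
The next round starts with at most $s+u\leq3u$ tree edges and fragments.
Thus every round but the first is paid for by the output of the preceding one.
\end{proof}

\begin{proposition}\label{prop:two}
On a table with $s$ entries, Algorithm~\ref{alg:two} lists the light bases at distance two with overhead $s+1$.
\end{proposition}
\begin{proof}
Consider a call $\mathsf{extend}(Y,f)$.
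Since $[Y,\{\mu(Y),f\}]$ is a base, $f$ forms a swap with an element of $Y$, so $\mu(Y)\prec f$.
The candidates therefore form a top part of $H_Y$.
Each parallelism test takes at most one oracle call.

An exit of a block parallel to $f$ is not parallel to $f$.
So a visited candidate that is parallel to $f$ is either the top of the heap or a child of a node not parallel to $f$.
In both cases it is the top of its block.
Hence, for each $Y$, every block is traversed at most once over all calls.
The nodes $z$ of a traversed block are parallel to $f$, and thus not to $\mu(Y)$, so the sets $[Y,\{\mu(Y),z\}]$ are light bases.

By induction on depth, every candidate $x$ that is not parallel to $f$ is visited.
This is clear if $x$ is the top of the heap, or if its parent is not parallel to $f$.
Otherwise $x$ is an exit of a block parallel to $f$.
The top of this block is the top of the heap, or a child of a candidate not parallel to $f$.
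So it is visited, and then so is $x$.

If $[Y,\{f,x\}]$ is full, then $x\in\row(e)$.
The calls therefore enforce rule (R), and the dual calls enforce (R$^*$).
By Theorem~\ref{thm:two}, the output is correct.

We charge each step either to a table entry or to a base that is being reported or has been reported.
Lines 1 and 3 cost $O(s)$.
In line 2, at most $s$ pairs $(e,f')$ are in the table.
Every other pair reports at least one base, namely the one with $f=\mu(e)$ and $e'=\mu(f')$, and each base is reported by at most two pairs.

Each base triggers at most two calls in line 4.
Apart from block traversals, a call costs $O(1)$ plus $O(1)$ per report, since every visited node other than the top makes a report or is a child of a node that does.
A base $[Y,\{f,x\}]$ is reported in this way only by $\mathsf{extend}(Y,f)$, $\mathsf{extend}(Y,x)$, and two dual calls.
A block traversal costs $O(1)$ per node, and each base is reported by at most one traversal and one dual traversal.
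So each table entry and each base is charged $O(1)$ in total.
\end{proof}

\begin{proposition}\label{prop:list}
Algorithm~\ref{alg:list} lists the light bases of $\C$ with overhead $|\C|+1$.
Every base other than the initial roots is output after its parent in the search tree.
\end{proposition}
\begin{proof}
Correctness follows from Lemma~\ref{lem:partition} and Proposition~\ref{prop:two}.
When an instance is expanded, its root and its swaps have already been output, and they pay for the overhead of Algorithm~\ref{alg:two}.
Each base is the root of one instance and a swap of at most one.
\end{proof}

\begin{proposition}\label{prop:select}
Algorithm~\ref{alg:select} returns $\tau_k(\B(\C),h)$ in expected time $O(|\C|+k)$.
\end{proposition}
\begin{proof}
\emph{Correctness.}
Replacing $h$ by $\tau_k(Z,h)$, for any $Z\subseteq\B(\C)$, does not change $\tau_k(\B(\C),h)$.
After line 3, every light base lies in exactly one of $P$ and $\B(\D)$.
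After line 4, fewer than $k$ members of $P$ are light.
Thus lines 4 and 7 return the right value.
If $k\leq c$, the algorithm returns in line 4, because an instance of $\D$ would have $c$ light ancestors in $P$.

\smallskip
\emph{Cost of one attempt.}
Line 1 takes $O(|\C|)$ time by linear-time selection \cite{bfprt}, and leaves $|\C|<k$.
Throughout line 3, $\D$ has fewer than $k$ roots and fewer than $k$ swaps.

We compute $\tau_k(Z,h)$ in line 3 by Lemma~\ref{lem:sample}.
The required listing is given by trimming and Proposition~\ref{prop:two}.
For $\Omega$ we take the set of ordered pairs of swaps of $\D$, so $|\Omega|<k^2$.
By Theorem~\ref{thm:exchange}(1) and Lemma~\ref{lem:minimal}, each member of $Z$ is obtained from two disjoint swaps in one table.
We identify it with the lexicographically first such pair.
Membership in $Z$ can then be tested with one oracle call and $O(1)$ lookups.

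After $h$ is lowered, the expansion outputs fewer than $k$ bases.
Lines 6 and 7 use Proposition~\ref{prop:list}, and line 7 lists fewer than $k$ bases.
So one attempt at lines 2--7 costs $O(k)$, apart from the recursive call.

\smallskip
\emph{Probability of success.}
Assume that line 5 is reached, so $k>c$ and $k'=\lceil k/10\rceil\leq k/5$.
Let $Z$ now be the set of light bases of $\D$.
Since depth equals distance, the current $h$, the set $P$, and the set $Z$ do not depend on $\pi$.
Let $a=\tau_k(Z,h)$ and $b=\tau_{40k}(Z,h)$.
By Lemma~\ref{lem:test}, the attempt succeeds if $a\leq x\leq b$.

Fewer than $k$ members of $Z$ weigh less than $a$.
If $x<a$, at least $k'$ of them lie in $\B(\D')$.
By Markov's inequality, this has probability at most $(k/100)/k'\leq1/10$.

The event $x>b$ is impossible if $b=h$, so assume that $b<h$.
Let $N\geq40k$ be the number of members of $Z$ of weight at most $b$.
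Let $N_D$ count those that lie in the instance $D\in\D$, and let $R=\sum_{D\in\D'}N_D$.
The collection $\C$ has at most $N+k\leq2N$ bases of weight at most $b$.
Applying Theorem~\ref{thm:spread} to each of its instances, with window $(-\infty,b]$, gives
\[
\mathbb E\sum_{D\in\D}N_D^2\leq4\varepsilon_cN^2 .
\]
Given $\pi$, the variable $R$ has mean $N/100\geq2k'$ and variance at most $\frac1{100}\sum_DN_D^2$.
If $x>b$, then $R<k'$.
Chebyshev's inequality, averaged over $\pi$, bounds the probability of this by
\[
\frac{4\varepsilon_cN^2/100}{(N/200)^2}=1600\,\varepsilon_c<\frac25 .
\]
So an attempt succeeds with probability at least $1/2$.

\smallskip
\emph{Total cost.}
Let $t(k)$ be the worst expected time after line 1.
Line 1 of the recursive call costs $O(k)$, since $|\D'|<2k$.
Attempts are independent and identically distributed, so Wald's identity gives $t(k)\leq2\,t(\lceil k/10\rceil)+O(k)$ for $k>c$.
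Also $t(k)=O(1)$ for $k\leq c$.
Since $\lceil k/10\rceil\leq k/5$ for $k>c$, we get $t(k)=O(k)$.
\end{proof}

We can now prove the main results.
For linear matroids, and in particular for graphs, the oracle is replaced by Lemma~\ref{lem:linear} below.

\begin{proof}[Proof of Theorem~\ref{thm:list}]
For a general matroid, we find a minimum base by repeatedly adding the lightest element that preserves independence, and then test all $r(m-r)$ possible swaps.
This takes $O(rm)$ time.
For a matrix, Gauss--Jordan elimination with the same greedy choice of pivot columns finds the base, and the coordinates of all columns in it, in $O(r^2m)$ operations.
For a graph, we use Theorem~\ref{thm:sensitivity} and Lemma~\ref{lem:swaps}, and output the swaps as they are found.
If the minimum base is not light there is nothing to list.
Otherwise we continue with Algorithm~\ref{alg:list} on the instance $(B,E)$.
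For any window, this lists the light bases with overhead $rm$, $r^2m$, or $m$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
Compute $B$ and all its swaps as above.
Algorithm~\ref{alg:select} with $h=\infty$ gives the $k$th smallest weight $\tau$.
List the $k_0<k$ bases of weight less than $\tau$.
If $\tau=\infty$, these are all the bases.
Otherwise, run the listing again with window $(-\infty,\tau]$ and stop it after $k$ outputs.
At least $k-k_0$ of them have weight $\tau$, and we keep the first $k-k_0$ of these.

Both runs use the same search tree, and parents are output before children.
So the $k$ chosen bases are closed under taking parents.
The records of the two runs are merged using a dictionary keyed by parent and swap.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
It suffices to compute the $k$th smallest weight $\tau$ in $O(m+k)$ time, since the listing in the preceding proof then has overhead $m$.

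Use Theorem~\ref{thm:sensitivity} to find $B$ and a swap of least gain for every edge that has one.
Let $Z_0$ be the set of these swaps, and let $h_0=\tau_k(Z_0,\infty)$.
Fewer than $2k$ edges occur in swaps of weight less than $h_0$.
Collapse or delete all other edges.

Let $Z$ be the set of swaps of weight less than $h_0$.
Apply Lemma~\ref{lem:sample} to $Z$, with Lemma~\ref{lem:swaps} on the reduced graph as the listing.
Here $\Omega$ is the set of pairs of a tree edge and a non-tree edge of the reduced graph.
Such a pair is a swap if and only if exactly one end of the non-tree edge lies below the tree edge.
Preorder and postorder numbers decide this in constant time.

We obtain $h=\tau_k(Z,h_0)\geq\tau$ in $O(k)$ time.
If $h=w(B)$, then $\tau=h$.
Otherwise, the table for $(-\infty,h)$ has fewer than $k$ entries, and Algorithm~\ref{alg:swaps} computes it.
On this table, Algorithm~\ref{alg:select} returns $\min(h,\tau)=\tau$ in $O(k)$ time.
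\end{proof}

\section{Dependence on the oracle}\label{sec:oracle}

\subsection{Linear matroids}
Suppose that $M$ is represented over a field.
For an instance with root $B$, let $A_{ef}$ be the coefficient of $e$ when $f$ is written in the basis $B$.
The swaps are the pairs with $A_{ef}\neq0$.
A graph is represented over $\mathbb F_2$, where all non-zero coefficients equal $1$.

\begin{lemma}\label{lem:linear}
If each entry $(e,f)$ of the input tables carries its coefficient $A_{ef}$, then Algorithms~\ref{alg:two}--\ref{alg:select} can be run within the same bounds with no oracle, counting field operations as steps.
\end{lemma}
\begin{proof}
Let $\tilde A$ agree with $A$ on the table and vanish elsewhere.
The set $[\{e,e'\},\{f,f'\}]$ is a base if and only if $\Delta=A_{ef}A_{e'f'}-A_{ef'}A_{e'f}$ is non-zero.
Suppose that the weight of this set lies in the window.
By Lemma~\ref{lem:minimal}, both factors of each non-zero product come from the table, so $\Delta$ can be computed from $\tilde A$.

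Thus the matroid represented by $[\,\mathrm{Id}\mid\tilde A\,]$ has $B$ as a minimum base, and has the same table and the same light bases at distance two as the instance.
We run Algorithm~\ref{alg:two}, and the membership test in the proof of Proposition~\ref{prop:select}, on this matroid.
Every query is then a $2\times2$ determinant of $\tilde A$.
Finally, a swap $(e',f')$ of the child at $(e,f)$ has coefficient $\Delta/A_{ef}$, so the new tables receive their true coefficients in constant time per entry.
\end{proof}

Over $\mathbb F_2$, a full set has $\Delta=0$.
So for graphs, lines 3 and 4 of Algorithm~\ref{alg:two} may be omitted.

\subsection{A lower bound}
For general matroids, the number of queries must grow with $k$.

\begin{proposition}\label{prop:lower}
Let $1\leq r<m$ and $k\leq\binom mr$.
An algorithm that is always correct, and accesses the matroid only through an independence oracle, makes at least $k$ queries to find $k$ smallest bases of the uniform matroid of rank $r$ on $m$ elements.
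\end{proposition}
\begin{proof}
For any $r$-set $T$, the other $r$-sets satisfy the base exchange axiom.
Indeed, if two of them differ in one element, the exchange turns one into the other.
If they differ in more, there are two possible exchanges, and at most one gives $T$.
The resulting matroid differs from the uniform one only in the answer to the query $T$.
So the algorithm must query every base it outputs.
\end{proof}

\appendix

\section{Technical lemmas}\label{sec:technical}

In both lemmas, $Z$ is a set of bases of weight less than $h$, and $\tau_j=\tau_j(Z,h)$.
We assume that, for every window contained in $(-\infty,h)$, the light members of $Z$ can be listed with overhead $k$.

\begin{lemma}\label{lem:test}
Given a guess $x\leq h$, one can in expected time $O(k)$ either compute $\tau_k$ or declare failure.
Failure does not occur if $\tau_k\leq x\leq\tau_{40k}$.
\end{lemma}
\begin{proof}
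List the members of weight less than $x$, and fail if $40k$ are found.
This happens only if $x>\tau_{40k}$.
If the list is complete and has at least $k$ members, return its $k$th smallest weight.
Otherwise $\tau_k\geq x$.
If $x=h$, return $h$.
If $x<h$, list the members of weight at most $x$, and return $x$ as soon as $k$ are found.
If there are fewer than $k$, then $x<\tau_k$, and we fail.
\end{proof}

\begin{lemma}\label{lem:sample}
Suppose also that $Z$ is identified with a subset of a set $\Omega$ of known size $O(k^2)$.
Suppose that in constant expected time one can draw a uniform element of $\Omega$, decide whether it lies in $Z$, and if so compute its weight.
Then $\tau_k$ can be computed in expected time $O(k)$.
\end{lemma}
\begin{proof}
Pad $\Omega$ to size $4kq$, where $q=O(k)$ is a positive integer.
Draw $q$ elements independently.
Let $x$ be the least weight of a drawn member of $Z$, or $h$ if none is drawn.

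Fewer than $k$ members weigh less than $\tau_k$, so $\Pr(x<\tau_k)\leq1/4$.
If $x>\tau_{40k}$, then $\tau_{40k}<h$ and all draws missed a fixed set of $40k$ members.
This has probability at most $(1-10/q)^q\leq\mathrm e^{-10}$.
So Lemma~\ref{lem:test} succeeds on $x$ with probability more than $1/2$, and we repeat until it does.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bfprt} M.~Blum, R.~W. Floyd, V.~Pratt, R.~L. Rivest, and R.~E. Tarjan, \emph{Time bounds for selection}, J. Comput. System Sci. 7 (1973).

\bibitem{broder} A.~Z. Broder, \emph{On the resemblance and containment of documents}, Compression and Complexity of Sequences, 1997.

\bibitem{brualdi} R.~A. Brualdi, \emph{Comments on bases in dependence structures}, Bull. Austral. Math. Soc. 1 (1969).

\bibitem{drt} B.~Dixon, M.~Rauch, and R.~E. Tarjan, \emph{Verification and sensitivity analysis of minimum spanning trees in linear time}, SIAM J. Comput. 21 (1992).

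\bibitem{epp92} D.~Eppstein, \emph{Finding the $k$ smallest spanning trees}, BIT 32 (1992).

\bibitem{paths} D.~Eppstein, \emph{Finding the $k$ shortest paths}, SIAM J. Comput. 28 (1998).

\bibitem{survey} D.~Eppstein, \emph{$K$-best enumeration}, arXiv:1412.5075.

\bibitem{egin} D.~Eppstein, Z.~Galil, G.~F. Italiano, and A.~Nissenzweig, \emph{Sparsification---a technique for speeding up dynamic graph algorithms}, J. ACM 44 (1997).

\bibitem{fr} R.~W. Floyd and R.~L. Rivest, \emph{Expected time bounds for selection}, Comm. ACM 18 (1975).

\bibitem{fre85} G.~N. Frederickson, \emph{Data structures for on-line updating of minimum spanning trees, with applications}, SIAM J. Comput. 14 (1985).

\bibitem{fre97} G.~N. Frederickson, \emph{Ambivalent data structures for dynamic 2-edge-connectivity and $k$ smallest spanning trees}, SIAM J. Comput. 26 (1997).

\bibitem{gabow} H.~N. Gabow, \emph{Two algorithms for generating weighted spanning trees in order}, SIAM J. Comput. 6 (1977).

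\bibitem{greene} C.~Greene, \emph{A multiple exchange property for bases}, Proc. Amer. Math. Soc. 39 (1973).

\bibitem{hq} H.~W. Hamacher and M.~Queyranne, \emph{$K$ best solutions to combinatorial optimization problems}, Ann. Oper. Res. 4 (1985).

\bibitem{ht} D.~Harel and R.~E. Tarjan, \emph{Fast algorithms for finding nearest common ancestors}, SIAM J. Comput. 13 (1984).

\bibitem{kr} S.~Kapoor and H.~Ramesh, \emph{Algorithms for enumerating all spanning trees of undirected and weighted graphs}, SIAM J. Comput. 24 (1995).

\bibitem{kkt} D.~R. Karger, P.~N. Klein, and R.~E. Tarjan, \emph{A randomized linear-time algorithm to find minimum spanning trees}, J. ACM 42 (1995).

\bibitem{kim} N.~Katoh, T.~Ibaraki, and H.~Mine, \emph{An algorithm for finding $K$ minimum spanning trees}, SIAM J. Comput. 10 (1981).

\bibitem{lawler} E.~L. Lawler, \emph{A procedure for computing the $K$ best solutions to discrete optimization problems and its application to the shortest path problem}, Management Sci. 18 (1972).

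\bibitem{lms} Y.~Luo, D.~Morozov, and L.~Scoccola, \emph{Computing Betti tables and minimal presentations of zero-dimensional persistent homology}, arXiv:2410.22242.

\bibitem{murty} K.~G. Murty, \emph{An algorithm for ranking all the assignments in order of increasing cost}, Oper. Res. 16 (1968).

\bibitem{schrijver} A.~Schrijver, \emph{Combinatorial Optimization: Polyhedra and Efficiency}, Springer, 2003.

\bibitem{stu} A.~Shioura, A.~Tamura, and T.~Uno, \emph{An optimal algorithm for scanning all spanning trees of undirected graphs}, SIAM J. Comput. 26 (1997).

\end{thebibliography}

\end{document}
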